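\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{closingtheorem}{Closing Theorem}
\newtheorem*{gaptheorem}{Gap Theorem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\wC}{\widehat{\mathbb{C}}}
\newcommand{\NN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\ovl}{\overline}
\newcommand{\Rat}{\operatorname{Rat}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The Closing Theorem]{The Closing Theorem for Almost Indifferent Cycles of Rational Maps}
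\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a closing theorem for rational maps of every degree: if a
repelling cycle has its multiplier within $\eps$ of the unit circle,
then a perturbation of size $O(\sqrt\eps)$ creates an indifferent
cycle, however long the period is. In particular, the repelling
multipliers of a stable rational map or polynomial stay away from the
unit circle.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Rat_d$ be the space of rational maps of degree $d\ge2$. A map is
called \emph{stable} if it has a neighborhood in $\Rat_d$ in which no
map has an indifferent cycle. These are the maps whose dynamics on the
Julia set persists under perturbation, and they form an open and dense
set \cite{MSS}, \cite[Chapter~4]{McM}. The central conjecture of the
subject says that stable maps are hyperbolic. For $z^2+c$ this would
be the main consequence of local connectivity of the Mandelbrot set.

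The Decoration Theorem \cite{D1,PR} describes the Mandelbrot set around
a small copy, but leaves open whether the infinitely renormalizable
parameters in the copy can be stable. For quadratic polynomials this
question has been studied through a priori bounds, under combinatorial
assumptions (see \cite{D2,KKL}). In higher degree, puzzles apply to
non-renormalizable polynomials \cite{KvS}. For a general rational map
no puzzle is available.

In smooth dynamics, the proof that stability implies hyperbolicity
\cite{Ma} starts from the lemma of Franks \cite{Fr}: a weakly hyperbolic
periodic orbit can be made non-hyperbolic by a small perturbation. A
rational map has finitely many coefficients, so it cannot be modified
at will along a long cycle. The following theorem is a substitute.

\begin{closingtheorem}
Let $f\in\Rat_d$ have no indifferent cycles. There is a constant $C$
such that the following holds for all sufficiently small $\eps>0$. If
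$f$ has a cycle of period $p$ whose multiplier satisfies
$1<|\rho|\le1+\eps$, then some map in $\Rat_d$ at distance at most
$C\sqrt\eps$ from $f$ has an indifferent cycle of period dividing $p$.
\end{closingtheorem}

The point is that nothing depends on $p$. An immediate consequence is:

\begin{gaptheorem}
If a rational map is stable, then there is an $\eps>0$ such that all
its repelling cycles satisfy $|\rho|\ge1+\eps$.
\end{gaptheorem}

Both theorems come from two inequalities. The multiplier of a repelling
cycle is a holomorphic function near $f$ in $\Rat_d$; we write $d\rho$
for its differential at $f$.

\begin{theorem}[Transversality]\label{thm:trans}
For every $f\in\Rat_d$ there is a $c>0$ such that all repelling cycles
with $|\rho|\le2$ satisfy
\[
\|d\rho\|+\log|\rho|\ \ge\ c\,|\rho-1| .
\]
\end{theorem}

\begin{theorem}[Tangency]\label{thm:tang}
If $f\in\Rat_d$ has no indifferent cycles, then there is a $C$ such
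that all repelling cycles satisfy $\log|\rho|\le C|\rho-1|^2$.
\end{theorem}

The closest earlier result is due to Levin \cite{L1}. He proved an
inequality of the form of Theorem~\ref{thm:trans} for $z^2+c$, with a
constant that decays exponentially in the period. Transversality at
non-repelling cycles of rational maps is due to Epstein and to Levin
(see \cite{E,L2}). Their tool is also ours: Thurston's contraction
principle \cite{DH}, applied to a quadratic differential with double
poles on the cycle. What we add is a lower bound for the contraction
that does not depend on the period.

\medskip
\noindent\textbf{Remark.} The Closing and Gap Theorems also hold within
the space of polynomials of degree $d$. Let $f$ be a polynomial and let
$\tilde f$ be a rational map at a small distance $r$ from it.
Interpolate between $\tilde f$ on a large disk and $f$ near $\infty$.
The resulting map has Beltrami coefficient $O(r)$, supported on an
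annulus that every orbit meets at most once. It is therefore
quasiconformally conjugate to a polynomial at distance $O(r)$ from $f$.
Indifferent cycles of $\tilde f$ lie in the disk and remain indifferent.

\medskip

Suppose a polynomial has connected Julia set, and a repelling cycle of
period $p$ has combinatorial rotation number with denominator $m$. The
Pommerenke--Levin--Yoccoz inequality \cite{Hu} gives
$\log|\rho|\le 2p\log d/m$. Hence:

\begin{cor}
A polynomial of any degree with connected Julia set is not stable if it
has repelling cycles for which $m/p$ is arbitrarily large.
\end{cor}

This applies to infinitely renormalizable polynomials having such a
sequence of satellite levels, whatever happens at the other levels and
at the other critical points.

\medskip
\noindent\textbf{Remark.} We do not prove density of hyperbolicity. The
Gap Theorem excludes one class of possible counterexamples in all
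degrees, but it does not show that multipliers grow with the period.
Our constants depend on $f$.

\subsection{Terminology and Notation}
We fix $f$, and measure distances in a fixed chart of $\Rat_d$ around
$f$. The cycle under consideration is $Z=\{z_j\}$. It is repelling, has
period $p$ and multiplier $\rho$, and we put $F=f^p$.

\textit{The constants $C$, $c$, and those implied in $O(\cdot)$, never
depend on the cycle.}

A \emph{branch} is a local holomorphic inverse of $F$. We write
$D(z,r)$ for a Euclidean disk. Quadratic differentials are identified
with their coefficients in the coordinate $z$, and $\|q\|=\int|q|$.
Integrals over plane sets are taken with respect to area.

\subsection{Outline of the paper}
In Section~\ref{sec:quad} we attach to the cycle a quadratic
differential $q$ and a number $E$, which measures the cancellation in
$F_*q$ per point of the cycle. It is at most
$C(\|d\rho\|+\log|\rho|)$, so the task is to bound $E$ from below.

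Section~\ref{sec:geom} contains the geometry. The map $F$ has degree
$d^p$ but only $O(p)$ critical values, and $q$ has only $O(p)$ zeros.
By the Gauss--Bonnet theorem there is thus a bounded amount of
complexity per point of the cycle. Area counts of this kind are
familiar from Thurston's pleated surfaces; for a recent use in complex
dynamics see \cite{Y}.

Section~\ref{sec:proof} has two cases. In the \emph{rotational} case
$\rho$ stays away from $1$. If $E$ were small, the branch fixing a
typical point of $Z$ would carry almost all the mass of $q$. It would
then have no monodromy, and would extend beyond its disk of
convergence. In the \emph{parabolic} case $\rho$ is close to $1$. Then
this branch almost preserves a $1$-form with large residues on $Z$, and
the lower bound comes from the residue theorem.

\section{Quadratic differentials}\label{sec:quad}

The map $f$ has a fixed point that is repelling or has multiplier $1$
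\cite[\S12]{Mi}. This point is not critical, so it has a second
preimage. We choose the coordinate so that
\[
f(0)=f(\infty)=0 .
\]
The sets $f^{-n}(\infty)$ are pairwise disjoint, so for large $n$ they
contain no critical points or critical values. Fix a set $A$ of three
points in one of them; then $A\cap f(A)=\emptyset$. Let $K$ be the
forward orbit of $A$. It is finite and contains $A$, $0$ and $\infty$.

\textit{From now on $p$ is so large that $F(K)=\{0\}$, and that $Z$
contains neither a point of $K$ nor a critical value of $f$.}

Let $\zeta_j$ be a linearizing coordinate for $F$ at $z_j$. There is a
unique meromorphic quadratic differential $q$ on $\wC$ with the
following properties: $q-(d\zeta_j/\zeta_j)^2$ is holomorphic at every
$z_j$, and all other poles of $q$ are simple and lie in $A$. It has at
most $2p-1$ zeros.

The next two lemmas are versions of arguments in \cite{E,L1,L2}.

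\begin{lemma}\label{lem:var}
$\|q-f_*q\|\le C\|d\rho\|$.
\end{lemma}

\begin{proof}
The polar parts of $q$ on $Z$ are invariant under $f$. Hence $q-f_*q$
has only simple poles, and they lie in the fixed finite set $B$
consisting of $A$, $f(A)$ and the critical values of $f$. Since
$|A|=3$, such a differential is determined by its residues on
$B\sm A$. It suffices to bound these.

Write a tangent vector to $\Rat_d$ as $\dot f=Df\cdot v$. Here $v$ is
any meromorphic vector field for which $Df\cdot v$ has no poles. In the
coordinates $\zeta_j$ the map $f$ is linear, and
\[
d\log\rho\,(\dot f)=\sum_j v'(z_j)=\sum_j\Res_{z_j}(qv).
\]

Let $b\in B\sm A$, and let $\tau$ be a holomorphic vector field near
$b$ with $\tau(b)\ne0$. Take the global vector field $v$ that has the
same polar parts as $f^*\tau$ on $f^{-1}(b)$, has no other poles,
equals $f^*\tau$ at the points of $A\cap f^{-1}(b)$, and vanishes at
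the other points of $A$. It does not depend on the cycle. Then
\[
\Res_b(\tau f_*q)=\sum_{f(x)=b}\Res_x(q\,f^*\tau)
=\sum_{x\notin Z}\Res_x(qv)=-d\log\rho\,(\dot f).
\]
As $q$ is holomorphic at $b$, the lemma follows.
\end{proof}

We have $F_*q=\sum_H H^*q$, where $H$ runs over all branches at a given
point. Define the \emph{defect} and its mean by
\[
\eta=\sum_H|H^*q|-|F_*q|+|q-F_*q|\ \ge 0,
\qquad E=\frac1p\int\eta .
\]

\begin{lemma}\label{lem:defect}
$E\le C(\|d\rho\|+\log|\rho|)$.
\end{lemma}

\begin{proof}
The operator $f_*$ does not increase norms, so
$\|q-F_*q\|\le p\|q-f_*q\|$. Let $U$ be the union of the disks
$\{|\zeta_j|<r\}$. Then $F^{-1}(U)$ contains the disks
$\{|\zeta_j|<r/|\rho|\}$, and as $r\to0$,
\[
\int_{\wC\sm U}\sum_H|H^*q|=\int_{\wC\sm F^{-1}(U)}|q|
\le\int_{\wC\sm U}|q|+2\pi p\log|\rho|+o(1).
\]
Now use $\eta\le\sum_H|H^*q|-|q|+2|q-F_*q|$ and Lemma~\ref{lem:var}.
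\end{proof}

The \emph{share} of a branch $H$ is the function $a_H=H^*q/q$. The
triangle inequality gives
\begin{equation}\label{eq:share}
\sum_H|a_H|\le1+\frac{\eta}{|q|},\qquad\qquad
|a_H|+|1-a_H|\le1+\frac{2\eta}{|q|}.
\end{equation}
So where $\eta/|q|$ is small, every share is close to the interval
$[0,1]$.

\section{The Geometric Construction}\label{sec:geom}

Let $S\subset\C$ consist of $Z$, the finite points of $K$, the finite
critical values of $F$, and the finite zeros of $q$. Then $|S|\le Cp$.
Every branch $H$ continues along every path in $\C\sm S$. Along such a
path $H$ and $a_H$ are holomorphic, and the maps $f^i\circ H$ with
$0\le i\le p$ omit $K$.

A branch is univalent on its disk of convergence. The radius of this
disk is finite, and its boundary contains a point of $S$.

\subsection{Area and energy}

Put $\delta(z)=\dist(z,S)$, and let $\lambda$ be the density of the
hyperbolic metric of $\C\sm S$. By the Gauss--Bonnet theorem,
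\begin{equation}\label{eq:GB}
\int\lambda^2\le Cp .
\end{equation}

\begin{lemma}\label{lem:area}
Suppose $D(z,\Lambda r)$ contains two points of $S$ at distance at
least $r/\Lambda$ from each other. Then
$1/(r\delta(z))\le C_\Lambda\,\lambda(z)^2$.
\end{lemma}

\begin{proof}
Let $v\in S$ be nearest to $z$. One of the two given points, say $v'$,
satisfies $r/(2\Lambda)\le|v-v'|\le2\Lambda r$. The density $\lambda$
is at least that of $\C\sm\{v,v'\}$. Finally, the square of the density
of $\C\sm\{0,1\}$ at $\zeta$ is at least $c_\Lambda/|\zeta|$ when
$|\zeta|\le2\Lambda^2$.
\end{proof}

We will use the following form of Green's formula. Let
$\Delta u=\mu+\dv X$ on $\wC$, where $\mu$ is a signed measure of total
variation $\|\mu\|$. Suppose the truncation
$\Phi=\min(\max(u-t,0),1)$ is continuous, has finite Dirichlet
integral, and is constant near the points where $u$ is infinite.
Testing against $\Phi$ gives
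$\|\nabla\Phi\|_2^2\le\|\mu\|+\|X\|_2\|\nabla\Phi\|_2$, and so
\begin{equation}\label{eq:green}
\int_{\{t<u<t+1\}}|\nabla u|^2\le2\|\mu\|+\int|X|^2 .
\end{equation}

\begin{lemma}\label{lem:w}
The function $w=\log|q|+2\log\delta$ satisfies $\|\Delta w\|\le Cp$ on
$\wC$. In particular $\int_{\{t<w<t+1\}}|\nabla w|^2\le Cp$ for all $t$.
\end{lemma}

\begin{proof}
The differential $q$ has $O(p)$ zeros and poles. The function
\[
\sum_{v\in S}\log|z-v|-\log\delta(z)
=\max_{v\in S}\sum_{v'\ne v}\log|z-v'|
\]
is subharmonic on $\C$ and grows like $(|S|-1)\log|z|$, so its Riesz
mass is $O(p)$. The truncations of $w$ are Lipschitz, and
\eqref{eq:green} applies with $X=0$.
\end{proof}

\subsection{Extending branches}

A Jordan curve of small spherical diameter has a well-defined
\emph{small side}.

\begin{lemma}\label{lem:small}
There is a $\sigma>0$ with the following property. Let $\gamma$ be a
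circle in $\C\sm S$, and let $H$ be a branch that is single-valued
along $\gamma$. If the curves $f^i(H(\gamma))$, $0\le i\le p$, have
spherical diameters at most $\sigma$, then $F$ maps the small side of
$H(\gamma)$ conformally onto the small side of $\gamma$.
\end{lemma}

\begin{proof}
Choose $\sigma$ so small that $f$ maps every spherical disk of radius
$\sigma$ into a hemisphere. Let $I$ be the small side of $H(\gamma)$,
let $x\in\partial I$, and let $D_i$ be the closed spherical disk of
radius $\sigma$ about $f^i(x)$. Then $I\subset D_0$. If
$f^i(I)\subset D_i$, then $f^{i+1}(I)$ is an open subset of a
hemisphere, and its boundary lies in
$f^{i+1}(\partial I)\subset D_{i+1}$. Hence
$f^{i+1}(I)\subset D_{i+1}$. So $F(I)\subset D_p$. Since $F$ maps
$\partial I$ homeomorphically onto $\gamma$, the argument principle
completes the proof.
\end{proof}

\subsection{Branches close to the identity}\label{ss:near}

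Let $H$ be a branch at $z\in\C$, with radius of convergence $R$. We
call it \emph{principal} if
\[
|H(z)-z|<R/10\qquad\text{and}\qquad|H'(z)-1|<1/10 .
\]
There is at most one principal branch at $z$. Indeed, if $H_1$, $H_2$
are principal and $R_1\le R_2$, then $H_1(z)\in H_2(D(z,R_2))$ by the
Koebe $1/4$-theorem. Applying $F$, we get $H_1(z)=H_2(z)$.

Let $\NN$ be the open set of points that have a principal branch. On
$\NN$ this branch $H$ is a holomorphic function, and $R$ is locally
$1$-Lipschitz. Put $\xi=H-\mathrm{id}$. By the Koebe distortion
theorem,
\begin{equation}\label{eq:koebe}
|H''|\le C_0/R(z),\qquad|H'''|\le C_0/R(z)^2
\qquad\text{on }D(z,R(z)/2),
\end{equation}
where $C_0\ge1$ is absolute.

Fix $\eps_1=1/100$ and an absolute constant $\eps_0>0$ much smaller
than $\eps_1^2/C_0$. \textit{In this subsection we assume
$|\rho-1|<\eps_0$.} Then $Z\subset\NN$ and $\xi$ vanishes on $Z$. Let
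$\Omega$ be the union of those components of
$\{z\in\NN:|\xi|<\eps_0R\}$ that meet $Z$.

\begin{proposition}\label{prop:omega}
If $\eps_0$ is small enough, then:
\begin{enumerate}
\item $|\xi'|<\eps_1$ on $\Omega$;
\item $\displaystyle\int_\Omega\frac1{R^2}\le\int_\Omega\frac1{R\delta}\le Cp$;
\item $\ovl\Omega$ is a compact subset of $\NN$, and $|\xi|=\eps_0R$ on
$\partial\Omega$;
\item $\Omega\cap A=\emptyset$.
\end{enumerate}
\end{proposition}

\begin{proof}
In each part, $R$ stands for the radius at the point considered.

(1) Otherwise $|\xi'(z)|=\eps_1$ for some $z\in\Omega$. On the disk
$D=D(z,\eps_1R/(2C_0))$ we have $|\xi'-\xi'(z)|\le\eps_1/2$. So
$|\xi|>2\eps_0R$ on $\partial D$, and the component of $z$ lies in $D$.
But $|\xi'|\ge\eps_1/2$ on $D$, so this component contains no point of
$Z$.

(2) We have $\delta\le R$. By Lemma~\ref{lem:area} and \eqref{eq:GB},
it is enough to show that the hypothesis of that lemma holds at every
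$z\in\Omega$, with $r=R$ and a fixed $\Lambda$.

Choose $v\in S$ with $|v-z|=R$. If the component of $z$ lies in
$D(z,R/4)$, take $v$ and a point of $Z$ in that component. Otherwise
there is an arc from $z$ to $\partial D(z,R/4)$ on which
$|\xi|\le2\eps_0R$. We show that in this case the annulus
\[
V=\{y: R/\Lambda<|y-v|<\Lambda R\}
\]
meets $S$, if $\Lambda\ge e^2$ is large enough in terms of $f$.

Suppose not. After an affine change of coordinate making $v=0$ and
$z=1$, the function $H(e^t)$ continues to the strip $|\Re t|<2$. It is
univalent on every disk of radius $1$ in this strip, and its value and
derivative at $0$ are close to $1$. By Koebe's theorem, all such
functions form a normal family on $|\Re t|<1$. Any limit as
$\eps_0\to0$ equals $e^t$ on a continuum, hence everywhere. So for
small $\eps_0$ the continuation of $H$ once around the circle
$\gamma=\partial D(v,R)$ stays $C^1$-close to the identity. The branch
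obtained after one turn is again principal. Therefore $H$ is
single-valued on $V$.

We return to the original coordinate. The maps $f^i\circ H$ send $V$
into $\wC\sm K$. By the Schwarz--Pick lemma, the curves
$f^i(H(\gamma))$ have spherical length $O(1/\log\Lambda)$. So for large
$\Lambda$, Lemma~\ref{lem:small} shows that $F$ maps the small side of
$H(\gamma)$ conformally onto the small side of $\gamma$. As $H$ is
close to the identity on $\gamma$, these two sides are both bounded or
both unbounded. If they are unbounded, then the small side of $\gamma$
contains $\infty$ and $F(\infty)=0$, which is impossible. If they are
bounded, then $H$ extends holomorphically to
$D(v,\Lambda R)\supset D(z,2R)$. This contradicts the definition of $R$.

(3) For a given cycle, the proof of (2) bounds $R$ below on $\Omega$,
in terms of the least distance between points of $S$. Also $\Omega$ is
bounded. Indeed, if $z\in\Omega$ were very large, then $R\le2|z|$, so
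$H(z)$ would be very large and $z=F(H(z))$ would be close to $0$. Now
(3) follows from (1).

(4) Let $x\in\Omega\cap A$. By Koebe's theorem $x\in H(D(x,R/100))$, so
$0=F(x)\in D(x,R/100)$. Hence both $x$ and $0$ lie in $H(D(x,R))$,
where $F$ is injective. But $F(x)=F(0)$.
\end{proof}

On $\Omega$ we define
\[
\omega=\frac{\sqrt{H'}}{\xi},\qquad\text{and we put}\qquad
\kappa=\rho^{1/2}-\rho^{-1/2},
\]
with principal square roots. Then $\Res_{z_j}\omega=-1/\kappa$. Also
$|\kappa|=|\rho-1|/|\rho|^{1/2}$ and
$\Re\kappa\ge\frac12\log|\rho|>0$.

We need two cutoff functions, both zero outside $\Omega$. On $\Omega$
they are Lipschitz functions of $g=|\xi|/R$ with values in $[0,1]$:
\begin{itemize}
\item $\chi=1$ where $g\le\eps_0/2$, and $\chi=0$ where $g\ge3\eps_0/4$;
\item $\chi_1=1$ where $g\le\eps_0/8$, and $\chi_1=0$ where
$g\ge\eps_0/4$.
\end{itemize}
Their gradients are $O(1/R)$. Where either gradient is non-zero,
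\begin{equation}\label{eq:zone}
c/R\le|\omega|\le C/R,\qquad|\xi'/\xi|\le C/R,\qquad
|\nabla\log|\omega||\le C/R .
\end{equation}
With $c_0=\eps_0/100$, we have $\chi=1$ on $D(z,2c_0R(z))$ for every
$z\in\supp\chi_1$.

Recall the residue theorem in the following form. If $\varphi$ is
Lipschitz with compact support, and $h$ is meromorphic near that
support with simple poles, then
\begin{equation}\label{eq:CP}
\sum_y\varphi(y)\Res_yh=-\frac1\pi\int h\,\bar\partial\varphi .
\end{equation}
Taking $h=\xi'/\xi$ and using Proposition~\ref{prop:omega}(2), we get
\begin{equation}\label{eq:zeros}
\sum_y\chi(y)\operatorname{ord}_y\xi\le Cp .
\end{equation}

The next argument is the usual use of the holomorphic index near a
multiple fixed point (see \cite[\S12]{Mi} and \cite{Bu}).
Proposition~\ref{prop:omega} makes it uniform.

\begin{proof}[Proof of Theorem~\ref{thm:tang}]
There are finitely many cycles of each period, and
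$\log|\rho|\le|\rho-1|$. So we may assume that $p$ is large and
$|\rho-1|<\eps_0$.

The zeros of $\xi$ in $\Omega$ are fixed points of $F$ with multipliers
close to $1$. None is indifferent. For large $p$ none is attracting,
because $f$ has only finitely many attracting cycles. Hence all poles
of $\omega$ are simple, and all residues have negative real part. By
\eqref{eq:CP} and \eqref{eq:zone},
\[
p\Re\frac1\kappa\le\frac1\pi\int|\omega||\bar\partial\chi|\le Cp .
\]
Therefore $\log|\rho|\le2\Re\kappa\le2C|\kappa|^2\le2C|\rho-1|^2$.
\end{proof}

\section{The Proof}\label{sec:proof}

\subsection{The Rotational Case}

\begin{proposition}\label{prop:rot}
There is no sequence of repelling cycles of $f$ with $p\to\infty$,
$|\rho|\to1$ and $E\to0$ along which $\rho$ stays away from $1$.
\end{proposition}

\begin{proof}
Suppose there is one. Constants may now depend on the lower bound for
$|\rho-1|$. Let $H_j$ be the branch that fixes $z_j$, and let $R_j$ be
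its radius of convergence.

\smallskip
\emph{Step 1: disjoint disks.} By Koebe's theorems, the image of $H_j$
contains $D(z_j,R_j/5)$, and on $D(z_j,R_j/2)$ we have
\begin{equation}\label{eq:lin}
H_j(z)-z_j=\rho^{-1}(z-z_j)\bigl(1+O(|z-z_j|/R_j)\bigr).
\end{equation}
Any point of $Z$ in $D(z_j,R_j/5)$ is thus fixed by $H_j$. Since $\rho$
stays away from $1$, \eqref{eq:lin} gives a $\tau_0\in(0,1/5)$ for
which the disks $D_j=D(z_j,\tau_0R_j)$ are pairwise disjoint.
Consequently:
\begin{itemize}
\item[(P)] for every $r$, a given point lies in a bounded number of the
disks $D(z_j,3R_j)$ with $r\le R_j\le2r$.
\end{itemize}

\smallskip
\emph{Step 2: test curves.} The set $S$ contains $z_j$ and a point at
distance $R_j$ from it. By Lemma~\ref{lem:area},
$1/(R_j\delta)\le C\lambda^2$ on $D(z_j,3R_j)$. By (P), the sum of
$1/R_j$ over all such disks containing a given point is at most $C$
times its largest term. So \eqref{eq:GB} gives
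\[
\sum_j\frac1{R_j}\int_{D(z_j,3R_j)}\frac1\delta\ \le\ Cp .
\]
Since $f(\infty)=0$, at least half of $Z$ lies in a fixed disk
$D(0,r_0)$. Hence, for a large constant $N$, at least $p/4$ indices $j$
are \emph{good} in the following sense:
\begin{itemize}
\item $|z_j|<r_0$;
\item $D_j$ contains no point of $K$ and at most $N$ zeros of $q$;
\item $\int_{D(z_j,3R_j)}1/\delta\le NR_j$.
\end{itemize}

Fix $\tau>0$ much smaller than $\tau_0/N$. For a good $j$, Fubini's
theorem provides two circles about $z_j$ and a radial segment joining
them, such that the line integral of $1/\delta$ over each of the three
is at most $C$. The inner circle $\gamma_j^-$ has radius
$r_j\in[\tau R_j,2\tau R_j]$. The outer circle $\gamma_j^+$ has radius
in $[\frac32R_j,2R_j]$. Let $\Gamma_j$ be the union of the three
pieces. Since $\delta$ is $1$-Lipschitz, $\delta\ge3bR_j$ on $\Gamma_j$
for some constant $b\in(0,\tau/10)$.

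Let $T_j$ and $T'_j$ be the neighborhoods of $\Gamma_j$ of widths
$2bR_j$ and $bR_j$. On $T_j$ we have $bR_j\le\delta\le3R_j$. By (P),
the sets $T_j$ have bounded overlap.

\smallskip
\emph{Step 3: a lower bound for $q$.} The function
$h=\log(R_j^2|q|)$ is harmonic on $T_j$, and $|h-w|\le C_1$ there. The
function $\phi=(z-z_j)^2q$ is holomorphic on $D_j$ with $\phi(z_j)=1$.
So $h\ge0$ at some point of $\gamma^-_j$.

Suppose $h\le-L$ at some point of $T_j'$, where $L\ge4C_1+1$. By the
maximum principle, each of the sets $\{h\ge0\}$ and $\{h\le-L\}$
contains a continuum of diameter at least $bR_j/2$, lying within
distance $\frac32bR_j$ of $\Gamma_j$. The capacity of such a pair of
continua in $T_j$ is bounded below. Hence
\[
\int_{T_j\cap\{-L<w<0\}}|\nabla w|^2\ge cL^2 .
\]
By Lemma~\ref{lem:w} and the bounded overlap, this happens for at most
$Cp/L$ indices. Fix $L$ large. Using the bounded overlap once more, we
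find a good index $j$ with
\begin{equation}\label{eq:goodj}
|q|\ge c/R_j^2\ \text{ on }T_j',\qquad\qquad\int_{T_j}\eta\le CE .
\end{equation}

\smallskip
\emph{Step 4: there is no monodromy.} Continue $H_j$ around
$\gamma_j^-$, along the segment, and once around $\gamma_j^+$. This
uses a chain of a bounded number of disks of radius $bR_j$ centered on
$\Gamma_j$, with consecutive centers at most $bR_j/2$ apart. Let $a$ be
the share of the continued branch. By \eqref{eq:share} and
\eqref{eq:goodj}, on each disk of the chain
\[
R_j^{-2}\int\bigl(|a|+|1-a|-1\bigr)\le CE\longrightarrow0 .
\]
Rescale so that $z_j=0$ and $R_j=1$, and pass to a subsequence. The
functions $a$ are bounded in $L^1$, so they converge locally uniformly.
The limits are holomorphic with values in $[0,1]$. Hence they are equal
to one constant $a_0$ along the whole chain.

Inside $\gamma_j^-$ we have
\[
a=\frac{\phi\circ H_j}{\phi}\left(\frac{(z-z_j)H_j'}{H_j-z_j}\right)^2,
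\qquad a(z_j)=1 .
\]
Every zero $y$ of $\phi$ in $D(z_j,r_j)$ gives a zero $H_j^{-1}(y)$ of
$\phi\circ H_j$. By \eqref{eq:lin}, its distance to $z_j$ is
$|\rho|(1+O(\tau))|y-z_j|$. So by Jensen's formula, the mean of
$\log|a|$ over $\gamma_j^-$ is at least $-N(C\tau+\log|\rho|)$, with an
absolute constant $C$. By the choice of $\tau$, we get $a_0\ge3/4$.

If the branches before and after the turn around $\gamma_j^+$ were
different, the first inequality in \eqref{eq:share} would give
$2a_0\le1$. So, far enough along the sequence, the continued branch $H$
is single-valued along $\gamma_j^+$.

\smallskip
\emph{Step 5: the branch extends.} For $0\le i\le p$ put
$G_i=f^i\circ H$. These maps omit $K$ on $D_j$ and along the chain, so
after rescaling they form a normal family.

The iterate $f^{2p-i}$ is injective on $G_i(D_j)$, because
$f^{p-i}\circ G_i=\mathrm{id}$ and $F$ is injective on $D_j$. On the
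other hand, $G_i(z_j)$ lies in the Julia set. High iterates are not
injective on any disk of a given radius centered in the Julia set,
since its images cover the Julia set after a bounded time. It follows
that every limit of the maps $G_i$ is constant on $D_j$, and hence
along the chain.

So the spherical diameters of the curves $G_i(\gamma^+_j)$ tend to $0$,
uniformly in $i$. The curves $\gamma_j^+$ and $H(\gamma_j^+)$ are close
to $z_j\in D(0,r_0)$, so their small sides are bounded. By
Lemma~\ref{lem:small}, $H$ extends holomorphically to the disk bounded
by $\gamma_j^+$. Following the radial segment back, we see that this
extension is $H_j$. Thus the radius of convergence of $H_j$ is at least
$\frac32R_j$, a contradiction.
\end{proof}

\subsection{Comparing Two Differentials}

\textit{For the next two subsections we assume $|\rho-1|<\eps_0$} and
use the notation of Section~\ref{ss:near}. The ratio
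\[
\psi=\frac{q}{\kappa^2\omega^2}
\]
is holomorphic on $\Omega$ by Proposition~\ref{prop:omega}(4). It
equals $1$ on $Z$. At any other zero of $\xi$ it vanishes to at least
twice the order of $\xi$. Put
\[
\Theta=\frac{|\psi|}{1+|\psi|},\qquad\qquad
\theta=\frac{|\psi|}{(1+|\psi|)^2}.
\]

\begin{lemma}\label{lem:energy}
$\displaystyle\int_{\{\chi=1\}}\theta\,|\psi'/\psi|^2\le Cp$.
\end{lemma}

\begin{proof}
We glue $\log|\psi|$ to the function $w$. On $\Omega$ put
$h=-2\log(|\omega|\delta)$, and on the sphere put
\[
u=w-2\log|\kappa|+\chi h .
\]
Then $u=\log|\psi|$ where $\chi=1$. Moreover $\Delta u=\mu+\dv X$, with
\[
\mu=(1-\chi)\Delta w+\chi\,\Delta\log|\psi|+\nabla\chi\cdot\nabla h,
\qquad X=h\nabla\chi .
\]
The first two terms of $\mu$ have total variation $O(p)$, by
Lemma~\ref{lem:w} and \eqref{eq:zeros}. Where $\nabla\chi\ne0$,
\eqref{eq:zone} gives $|\nabla h|\le C/\delta$ and
$|h|\le C+2\log(R/\delta)$. Hence
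\[
\int|\nabla\chi||\nabla h|+\int|X|^2
\le C\int_\Omega\frac1{R\delta}\le Cp .
\]

Near each of its finitely many singular points $y\in\Omega$, the
function $u$ has the form $k(z)\log|z-y|$ plus a Lipschitz function,
where $k\ge0$ is Lipschitz. So \eqref{eq:green} applies, and gives
$\int_{\{t<u<t+1\}}|\nabla u|^2\le Cp$ for every $t$. Where $\chi=1$ we
have $\theta\le e^{-|u|}$. Summing over integers $t$ proves the lemma.
\end{proof}

For $z\in\supp\chi_1$ with $\psi(z)\ne0$, let $s(z)$ be the largest
$s\le c_0R(z)$ such that $|\psi/\psi(z)-1|\le1/2$ on $D(z,s)$.

\begin{lemma}\label{lem:s}
$\displaystyle\int_{\supp\chi_1}\theta/s^2\le Cp$.
\end{lemma}

\begin{proof}
The points with $s=c_0R$ contribute $O(p)$ by
Proposition~\ref{prop:omega}(2). Let $s=s(z)<c_0R(z)$, and put
$\phi=\psi/\psi(z)-1$. By the Schwarz lemma, $|\phi|\le1/4$ on
$D(z,s/2)$. By the maximum principle, every circle about $z$ with
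radius between $s$ and $2s$ contains a point where $|\phi|\ge1/2$.

Let $1/4<t<1/2$. If the level set $\{|\phi|=t\}$ meets all these
circles, then its length in $D(z,2s)$ is at least $s$. If it misses one
of them, then it crosses every radius outside $D(z,s/2)$, and the same
bound holds. By the coarea formula,
\[
\int_{D(z,2s)\cap\{|\phi|<1/2\}}|\phi'|\ \ge\ s/4 .
\]
On the domain of integration $\chi=1$, the weight $\theta$ is
comparable to $\theta(z)$, and $|\phi'|$ is comparable to
$|\psi'/\psi|$.

Let $G$ equal $\theta^{1/2}|\psi'/\psi|$ where $\chi=1$, and $0$
elsewhere. We have shown that $\theta(z)^{1/2}/s(z)$ is at most $C$
times the Hardy--Littlewood maximal function of $G$ at $z$. The maximal
operator is bounded on $L^2$, and $\int G^2\le Cp$ by
Lemma~\ref{lem:energy}.
\end{proof}

Now put $\beta=\psi'/(\psi\omega)$. This is the logarithmic derivative
of $\psi$ in the coordinate $\int\omega\,dz$, in which $H$ is almost
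the translation by $1$. Small defect forces $\beta$ to be almost
negative.

\begin{lemma}\label{lem:cone}
Almost everywhere on $\supp\chi_1$,
\[
\tfrac12|\beta|+\Re\beta\ \le\ \frac{2\eta}{|q|}+C\,\frac{|\xi|^2}{s^2}.
\]
\end{lemma}

\begin{proof}
Put $\beta_0=\xi\psi'/\psi=\beta\sqrt{H'}$ and $t=|\xi|/s$. Since
$|H'-1|<\eps_1$, we have
$\frac12|\beta|+\Re\beta\le|\beta_0|+\Re\beta_0$. Cauchy's estimate
gives $|\beta_0|\le t/2$. This proves the lemma when $t>1/4$.

Let $t\le1/4$ and $y=H(z)$. From the definitions of $\psi$ and
$\omega$, the share of the principal branch is
\[
a_H(z)=\frac{\psi(y)}{\psi(z)}\cdot
\frac{H'(z)H'(y)(y-z)^2}{(H(y)-H(z))^2}.
\]
The first factor is $1+\beta_0+O(t^2)$. The second is
$1+O(|\xi|^2/R^2)$, by \eqref{eq:koebe} and Taylor's formula at the
midpoint of $z$ and $y$ (this is the classical expansion defining the
Schwarzian derivative). Hence $a_H-1=\beta_0+O(t^2)$. Finally, by
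\eqref{eq:share},
\[
|a_H-1|+\Re(a_H-1)\le|a_H-1|+|a_H|-1\le2\eta/|q| .\qedhere
\]
\end{proof}

\subsection{The Parabolic Case}

\begin{proposition}\label{prop:par}
If $p$ is large and $|\rho-1|$ is small enough, then $E\ge c|\rho-1|$.
\end{proposition}

\begin{proof}
Apply \eqref{eq:CP} to $\omega$ and $\varphi=\chi_1\Theta$. Each point
of $Z$ contributes $-1/(2\kappa)$. The other poles of $\omega$, simple
or not, contribute nothing, since $\Theta$ vanishes there to at least
twice their order. We have
$\bar\partial\Theta=\frac12\theta\,\ovl{\beta\omega}$. The term with
$\bar\partial\chi_1$ is $O(p)$, by \eqref{eq:zone} and
Proposition~\ref{prop:omega}(2). Therefore
\[
I:=\int\chi_1\theta\,\beta\,|\omega|^2=\frac{\pi p}{\ovl\kappa}+O(p).
\]
Since $\Re\kappa>0$, it follows that
\[
\tfrac12|I|+\Re I\ \ge\ \frac{\pi p}{2|\kappa|}-Cp .
\]

On the other hand,
\[
\frac{\theta|\omega|^2}{|q|}=\frac{\theta}{|\kappa|^2|\psi|}
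\le\frac1{|\kappa|^2},\qquad\qquad|\omega\xi|^2\le2 .
\]
So Lemmas~\ref{lem:cone} and~\ref{lem:s} give
\[
\tfrac12|I|+\Re I\ \le\ \int\chi_1\theta\,|\omega|^2
\bigl(\tfrac12|\beta|+\Re\beta\bigr)\ \le\ \frac{2pE}{|\kappa|^2}+Cp .
\]
Comparing the two bounds, we get
$E\ge\frac\pi4|\kappa|-C|\kappa|^2$.
\end{proof}

\subsection{Closing the Cycle}

\begin{proof}[Proof of Theorem~\ref{thm:trans}]
If the theorem fails, there are repelling cycles with $|\rho|\le2$ and
\[
\frac{\|d\rho\|+\log|\rho|}{|\rho-1|}\longrightarrow0 .
\]
Then $|\rho|\to1$. Also $p\to\infty$, since the ratio is positive for
every cycle. By Lemma~\ref{lem:defect}, $E/|\rho-1|\to0$. Pass to a
subsequence along which $\rho$ converges. A limit other than $1$
contradicts Proposition~\ref{prop:rot}, and the limit $1$ contradicts
Proposition~\ref{prop:par}.
\end{proof}

\begin{proof}[Proof of the Closing Theorem]
Suppose that no map in the ball of radius $r\le1$ about $f$, in our
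chart, has an indifferent cycle of period dividing $p$. Then the given
cycle continues holomorphically over the ball and stays repelling. So
$\log|\rho|$ is a positive pluriharmonic function there, and Harnack's
inequality gives $\|d\rho\|\le C\log|\rho|/r$ at $f$. By
Theorems~\ref{thm:trans} and~\ref{thm:tang},
\[
\frac{C\log|\rho|}{r}\ \ge\ |\rho-1|\ \ge\ c\sqrt{\log|\rho|}.
\]
Hence $r\le C\sqrt{\log|\rho|}\le C\sqrt\eps$. For small $\eps$ the
ball of radius $2C\sqrt\eps$ lies in the chart, and it must therefore
contain a map with an indifferent cycle of period dividing $p$.
\end{proof}

A stable map has no indifferent cycles, and lies at a positive distance
from all maps that have one. So the Gap Theorem follows.

\end{document}
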